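\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bw}{{\bar w}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\re}{Re}

\title[Compactness of embedded Willmore tori]{Compactness of embedded Willmore tori\\ {\small -- non-degeneration of the complex structure}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
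We prove that embedded Willmore tori in $S^3$ with bounded energy subconverge smoothly modulo M\"obius transformations. No assumption is made on the complex structures, and the energy bound is arbitrary. The same holds for immersed Willmore tori whose energy stays below a constant less than $12\pi$. The main step is an obstruction theorem: Willmore tori cannot converge to a closed chain of finitely many round spheres and catenoids. Along such a chain, the conserved residue moves the conformal Gauss map in one direction, so the chain cannot close up.
\end{abstract}
\maketitle

\section{Introduction}

A sequence of closed Willmore surfaces with bounded energy and genus can diverge in two ways: curvature can concentrate, and the complex structure can degenerate. When the second possibility is excluded by hypothesis, much is known. Bernard and Rivi\`ere \cite{BR} proved the energy identity, and Li and Yin \cite{LY} gave another proof based on a three-circle theorem. Li \cite{Li} proved that \emph{embedded} Willmore surfaces in $\R^3$ then subconverge smoothly modulo M\"obius transformations. For immersed tori, the same conclusion holds below the energy $12\pi$, by Laurain--Rivi\`ere \cite{LR} and Marque \cite{Mq}.

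Without a hypothesis on the complex structure, Kuwert and Sch\"atzle \cite{KS} proved compactness for tori with energy at most $8\pi-\delta$; see also \cite{R}. In that range the energy bound alone prevents degeneration. This is no longer so above $8\pi$, where long collars carrying nonzero residues have to be considered. Such collars were studied by Laurain--Rivi\`ere \cite{LR} and by Martino \cite{Mt}. Li, Yin and Zhou \cite{LYZ} computed their energy and the limit of their Gauss map in terms of the residue. The degeneration of general immersions at the level $8\pi$ is described in \cite{SSW}.

These works describe what a collar looks like if it forms. This paper asks whether it forms at all.
{\it
\begin{itemize}
\item[Q1)] Can the complex structures of embedded Willmore surfaces with bounded energy and fixed genus degenerate?
\item[Q2)] Do the compactness theorems of \cite{Li,LR,Mq} hold without an assumption on the complex structure?
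\end{itemize}}

We answer both questions in genus one. For an immersion $f$ into $S^3$ we put $W(f)=\int(1+H^2)\,dV$, where $H$ is the average of the principal curvatures. This quantity is M\"obius invariant, it bounds the area, and it equals $4\pi$ for a round sphere.

\begin{thm}\label{thm:main}
Let $f_k:T^2\to S^3$ be Willmore immersions with $\sup_kW(f_k)<\infty$. Assume that either
\begin{itemize}
\item[a)] every $f_k$ is an embedding, or
\item[b)] $\sup_k W(f_k)<12\pi$.
\end{itemize}
Then there are M\"obius transformations $\Xi_k$ and diffeomorphisms $\psi_k$ of $T^2$ such that a subsequence of $\Xi_k\circ f_k\circ\psi_k$ converges in $C^\infty$ to a Willmore immersion. In particular, the complex structures stay in a compact subset of the moduli space.
\end{thm}

\begin{rem}
Part a) is an analogue for Willmore tori of the Choi--Schoen compactness theorem for minimal surfaces \cite{CS}. There are infinitely many embedded Willmore tori up to M\"obius transformations \cite{P}. In $\R^4$, every conformal class of tori contains an immersed Willmore torus of energy $12\pi$ \cite{LSch}.
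\end{rem}

\begin{rem}
We do not settle Q1) and Q2) in genus at least two. There a separating curve can pinch. The residue along such a curve vanishes, and our method gives no obstruction. We also do not know whether $12\pi$ is optimal in b).
\end{rem}

Theorem \ref{thm:main} follows from an alternative which holds for all Willmore tori. Blow-up limits are defined in Section \ref{sec:proof}.

\begin{thm}\label{thm:alt}
Let $f_k:T^2\to S^3$ be Willmore immersions with bounded energy. Then either a subsequence converges as in Theorem \ref{thm:main}, or a subsequence has a blow-up limit which, after a stereographic projection, is a non-planar complete branched minimal surface of genus zero and finite total curvature, and is not a simply covered catenoid.
\end{thm}

To state the main step we need some notation. We regard $S^3$ as the projectivized light cone of $\R^{4,1}$, and extend $\la\cdot,\cdot\ra$ complex bilinearly and to exterior powers. Let $f$ be a conformal immersion in a coordinate $w=t+i\theta$. Let $F$ be its lift to the forward light cone with $\la F_t,F_t\ra=\la F_\theta,F_\theta\ra=1$. The conformal Gauss map $Y$ is the unit vector orthogonal to $F,F_t,F_\theta$ and $\Delta F$. Following \cite{BPP}, the equation
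\[
F_{ww}=-\tfrac s2F+\kappa Y
\]
defines two M\"obius invariant functions, the Hopf differential $\kappa$ and the Schwarzian $s$. A twice punctured round sphere and a catenoid, parametrized by $\R\times S^1$, have the invariants
\begin{equation}\label{eq:models}
(\kappa,s)=(0,-\tfrac12)\qquad\text{and}\qquad(\kappa,s)=(\pm\tfrac12\sech t,\ \sech^2t-\tfrac12)
\end{equation}
respectively. The proof of Theorem \ref{thm:alt} reduces to the following situation.

{\it
For $k\in\mathbb N$, let $f_k:\R\times S^1\to S^3$ be a conformal Willmore immersion with $f_k(t+T_k,\theta+\vartheta_k)=f_k(t,\theta)$. For a fixed $N\ge1$, let $t_k^j$, $j\in\Z$, satisfy $t_k^{j+N}=t_k^j+T_k$ and $t_k^{j+1}-t_k^j\to+\infty$. Assume:
\begin{itemize}
\item[A1)] for every $j$, $(\kappa_k,s_k)(t_k^j+t,\theta)$ converges in $C^\infty_{loc}$ to the invariants of the catenoid, with a sign that may depend on $j$;
\item[A2)] if $\min_j|t_k-t_k^j|\to\infty$, then $(\kappa_k,s_k)(t_k+t,\theta)\to(0,-\frac12)$ in $C^\infty_{loc}$.
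\end{itemize}}

\begin{thm}\label{thm:chain}
No sequence satisfies A1) and A2).
\end{thm}

Neither embeddedness nor a condition on the residues is assumed here. In particular, the rotating necks of \cite{LYZ} are allowed.

We write $X^*(t)=\frac1{2\pi}\int_0^{2\pi}X(t,\theta)\,d\theta$ for the mean of a function $X$. The residue
\[
\mu=(Y\wedge Y_t)^*\in\Lambda^2\R^{4,1}
\]
is independent of $t$. It collects the conserved quantities of the M\"obius group (compare \cite{Ber,LR,LYZ}). Its size depends on the M\"obius frame, and we measure it in the frame adapted to the circle $\{t\}\times S^1$. The vector $F^*(t)$ is timelike. Let $o(t)\in\mathbb H^4$ be its normalization, and set
\[
|x|_t^2=\la x,x\ra+2\la x,o(t)\ra^2\quad(x\in\R^{4,1}).
\]
This Euclidean norm extends to exterior powers. Finally, put
\[
m(t)=|\mu|_t,\qquad \eps(t)^2=\big(|\kappa|^2+|\kappa_\bw|^2\big)^*(t).
\]

Our first tool is a decay estimate of three-circle type, in the spirit of \cite{LY,LYZ}. It says that the residue controls the curvature with no loss in the exponent.

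\begin{thm}\label{thm:decay}
Under A1) and A2), there is $C$ such that $C^{-1}\eps(t)\le m(t)\le C\eps(t)$ for all $t$ and all large $k$.
\end{thm}

The second tool compares the frames of different necks. It rests on the sign of a second order term in the residue.

\begin{thm}\label{thm:position}
Assume A1) and A2), and translate $t$ so that $m$ attains its minimum $m_0$ at $t=0$. Then $m_0\to0$ and, along a subsequence,
\[
m(t)\ge C^{-1}m_0\,e^{\dist(o(t),o(0))}\quad\text{for all }t,\qquad T_k\le C\log(1/m_0).
\]
\end{thm}

With these two theorems, the mean curvature spheres along all the necks are shown to lie close to one fixed pencil of spheres, and to advance through this pencil at unit speed. The period $T_k$ is too short for them to return, and Theorem \ref{thm:chain} follows. The model for this argument is classical: on a minimal cylinder with vertical flux, the mean height is a linear function of $t$. That the conformal Gauss map of a neck follows a geodesic goes back to \cite{Mt}; see \cite{LYZ} for the Gauss map.

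Section \ref{sec:decay} contains the proof of Theorem \ref{thm:decay}. In Section \ref{sec:limit} we compute the limit of a neck to second order, and in Section \ref{sec:position} we prove Theorem \ref{thm:position}. Theorem \ref{thm:chain} is proved in Section \ref{sec:chain}, and Theorems \ref{thm:main} and \ref{thm:alt} in Section \ref{sec:proof}. Section \ref{sec:ex} gives two examples. The structure equations are collected in the appendix.

\section{A three-circle estimate on the neck}\label{sec:decay}

In Sections \ref{sec:decay}--\ref{sec:chain} we assume A1) and A2), take $k$ large, and usually omit it from the notation. The invariants are bounded in $C^\infty$. Hence $|\cdot|_t$ is uniformly equivalent to the norm defined by the moving frame at any $(t',\theta)$ with $|t'-t|\le1$ (see the appendix). In particular,
\begin{equation}\label{eq:lip}
m(t)\le C,\qquad m(t')\le e^{C|t'-t|}m(t).
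\end{equation}

\subsection{The equations}
Put
\[
\alpha=\kappa_\bw+\tfrac12\kappa,\qquad\beta=\kappa_\bw-\tfrac12\kappa,\qquad\sigma=s+\tfrac12,\qquad Z=(\alpha,\beta,\sigma).
\]
Then $\kappa=\alpha-\beta$, and the equations \eqref{eq:GW} become
\begin{equation}\label{eq:system}
\begin{aligned}
\alpha_t&=-i\alpha_\theta+\alpha-\bar\sigma\kappa,\qquad\quad
\beta_t=-i\beta_\theta-\beta-\bar\sigma\kappa,\\
\sigma_t&=-i\sigma_\theta+12\,\overline{\kappa_\bw}\,\kappa+4\bar\kappa\kappa_w.
\end{aligned}
\end{equation}
An integer subscript $n$ denotes the coefficient of $e^{in\theta}$, and $\|\cdot\|$ is the norm of $L^2(S^1,d\theta/2\pi)$. For the linear part of \eqref{eq:system}, the coefficients $\alpha_n,\beta_n,\sigma_n$ grow at the exponential rates $n+1$, $n-1$, $n$. The coefficients with rate zero are $\alpha_{-1},\beta_1$ and $\sigma_0$. We put
\[
d(t)=\big(|\alpha_{-1}|^2+|\beta_1|^2\big)^{1/2}.
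\]

Let $\eta>0$ be small. By A2), for all sufficiently large $R$ and then all large $k$,
\[
\|\kappa\|_{C^1}+\|\sigma\|_{C^1}\le\eta\quad\text{on }J_j\times S^1,\qquad J_j=[t^j+R,\ t^{j+1}-R].
\]
We call the intervals $J_j$ the \emph{necks}. Fix one of them, $J=[a,b]$, and put
\[
g(t)=e^{-(t-t^j)}+e^{-(t^{j+1}-t)}.
\]
By A1) and \eqref{eq:models},
\begin{equation}\label{eq:ends}
\|Z(a)\|+\|Z(b)\|\le Ce^{-R},\qquad|\beta_0(a)|\ge\tfrac12e^{-R},\qquad|\alpha_0(b)|\ge\tfrac12e^{-R}.
\end{equation}
In the three lemmas below, $C$ does not depend on $k$, $\eta$ or $R$. We take $\eta$ small and $R$ large as needed.

The first lemma uses that the surface closes up in the $\theta$ direction.

\begin{lem}\label{lem:close}
On $J$ we have $|\sigma_0|\le C\|Z\|^2$.
\end{lem}

\begin{proof}
Write \eqref{eq:frame} as $\Phi_w=\Phi U$, $\Phi_\bw=\Phi V$ for the frame $\Phi=(F,F_w,F_\bw,G,Y)$. Then $\Phi_\theta=\Phi B$ with $B=i(U-V)$. Let $U_0,B_0$ be the values of $U,B$ at $Z=0$, and let $B_1=B-B_0$, so that $|B_1|\le C|Z|$. The constant matrices $U_0,B_0$ belong to the round sphere. Therefore they commute, and $e^{2\pi B_0}=I$.

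The matrix $\Psi(\theta)=\Phi(t,0)^{-1}\Phi(t,\theta)e^{-\theta B_0}$ satisfies $\Psi(0)=\Psi(2\pi)=I$ and $\Psi_\theta=\Psi e^{\theta B_0}B_1e^{-\theta B_0}$. Hence $|\Psi-I|\le C\|Z\|$ and
\[
\Big|\int_0^{2\pi}e^{\theta B_0}B_1e^{-\theta B_0}d\theta\Big|\le C\|Z\|^2.
\]
Multiplying by $U_0$ and taking the trace gives $|(\tr B_1U_0)^*|\le C\|Z\|^2$.

The matrix $U_0$ acts by $F\mapsto F_w\mapsto\frac14F$, $F_\bw\mapsto\frac12G$, $G\mapsto\frac12F_\bw$, $Y\mapsto0$. The terms of $B_1$ that are linear in $\kappa,\kappa_\bw$ exchange $Y$ and $Y^\perp$, so they do not contribute to the trace. The terms containing $\sigma$ act by
\[
F_w\mapsto-\tfrac i2\sigma F,\qquad F_\bw\mapsto\tfrac i2\bar\sigma F,\qquad G\mapsto-i\sigma F_\bw+i\bar\sigma F_w.
\]
Thus $\tr B_1U_0=-i\sigma+O(|\kappa|^2)$, which proves the lemma.
\end{proof}

\subsection{Decay estimates}
We first prove a rough estimate and then improve the exponent.

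\begin{lem}\label{lem:rough}
On $J$ we have $\|Z\|\le C(d+g^{3/4})$.
\end{lem}

\begin{proof}
The nonlinear terms in \eqref{eq:system} have norm at most $C\eta\|Z\|$. Let $Z^-$ and $Z^+$ be the parts of $Z$ with rates $\le-1$ and $\ge1$. Fix $t\in J$ and set
\[
M=\max_{\tau\in J}e^{-\frac34|\tau-t|}\|Z(\tau)\|.
\]
We apply Duhamel's formula to $Z^-$ starting from $a$, to $Z^+$ starting from $b$, and to $(\alpha_{-1},\beta_1)$ starting from $t$. This gives
\begin{align*}
\|Z^-(\tau)\|&\le e^{-(\tau-a)}\|Z(a)\|+C\eta Me^{\frac34|\tau-t|},\\
\|Z^+(\tau)\|&\le e^{-(b-\tau)}\|Z(b)\|+C\eta Me^{\frac34|\tau-t|},\\
d(\tau)&\le d(t)+C\eta Me^{\frac34|\tau-t|}.
\end{align*}
Moreover $|\sigma_0|\le C\eta\|Z\|$ by Lemma \ref{lem:close}. Together with \eqref{eq:ends}, these inequalities yield $M\le d(t)+Cg(t)^{3/4}+C\eta M$. The last term can be absorbed, and $\|Z(t)\|\le M$.
\end{proof}

\begin{lem}\label{lem:sharp}
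On $J$ we have $\eps\le C(g+d)\le C^2(|\alpha_0|+|\beta_0|+d)$.
\end{lem}

\begin{proof}
Let $S=\|\bar\sigma\kappa\|$ be the size of the source term in the equations for $\alpha$ and $\beta$. Since $\|\sigma\|_{L^\infty}^2\le C\|\sigma\|(\|\sigma\|+\|\sigma_\theta\|)\le C\|\sigma\|$, Lemma \ref{lem:rough} gives
\[
S\le C\|Z\|^{3/2}\le Cg^{9/8}+C\eta^{1/2}d.
\]
Also $|d'|\le CS$. If $\eta$ is small, Gronwall's inequality shows that for $t,\tau\in J$,
\begin{align*}
d(\tau)&\le e^{\frac12|\tau-t|}d(t)+C\Big|\int_t^\tau e^{\frac12|\tau-\tau'|}g(\tau')^{9/8}d\tau'\Big|\\
&\le Ce^{\frac12|\tau-t|}\big(d(t)+g(t)\big)+Cg(\tau)^{9/8}.
\end{align*}
We have $g(\tau)\le e^{|\tau-t|}g(t)$ and $\int_Jg^{1/8}\le Ce^{-R/8}$. It follows that
\begin{equation}\label{eq:I}
I(t):=\int_Je^{-|t-\tau|}S(\tau)\,d\tau\le C\big(e^{-R/8}+\eta^{1/2}\big)\big(g(t)+d(t)\big).
\end{equation}
By Duhamel's formula and \eqref{eq:ends}, the parts of $(\alpha,\beta)$ with nonzero rate have norm at most $Cg+CI$. This proves the first inequality. The same formula gives
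\[
|\beta_0(t)|\ge\tfrac12e^{-(t-t^j)}-I(t),\qquad|\alpha_0(t)|\ge\tfrac12e^{-(t^{j+1}-t)}-I(t).
\]
With \eqref{eq:I}, this proves the second inequality.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}
By \eqref{eq:frame},
\begin{equation}\label{eq:Yw}
Y_w=\alpha\,(F-2F_\bw)+\beta\,(F+2F_\bw).
\end{equation}
The round sphere, with invariants $(0,-\frac12)$, has the lift
\begin{equation}\label{eq:flat}
F_\infty=\tfrac12(e^tn_++e^{-t}n_-)+\cos\theta\,e_1+\sin\theta\,e_2.
\end{equation}
Here $n_\pm$ are null vectors with $\la n_+,n_-\ra=-2$, and $e_1,e_2$ are orthonormal and orthogonal to $n_\pm$. With $e=e_1-ie_2$,
\begin{equation}\label{eq:flat2}
F_\infty-2\partial_\bw F_\infty=e^{-t}n_-+e^{i\theta}e,\qquad F_\infty+2\partial_\bw F_\infty=e^tn_++e^{-i\theta}\bar e.
\end{equation}

Let $t\in J$. Along $\{t\}\times S^1$, the frame is $C\eta$-close to the frame of a model \eqref{eq:flat} along $\{0\}\times S^1$. Taking the mean of \eqref{eq:Yw}, we obtain
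\[
\tfrac12(Y^*)'=\alpha_0n_-+\beta_0n_++\alpha_{-1}e+\beta_1\bar e+O(\eta\eps).
\]
By Lemma \ref{lem:sharp}, $|(Y^*)'|_t$ is therefore comparable with $\eps$.

From \eqref{eq:Yw} we also get $|Y-Y^*|_t\le C\eps$. Since $\la Y,Y_t\ra=0$, this implies $\la Y(t,0),(Y^*)'\ra=O(\eps^2)$. So $|Y^*\wedge(Y^*)'|_t$ is comparable with $\eps$ as well. Finally,
\begin{equation}\label{eq:split}
\mu=Y^*\wedge(Y^*)'+K,\qquad K=\big((Y-Y^*)\wedge Y_t\big)^*,
\end{equation}
and $|K|_t\le C\eps^2$. This proves the theorem on the necks.

We now fix $\eta$ and $R$, and from here on constants may depend on them and on $N$. On the remaining intervals $|t-t^j|\le R$, both $\eps$ and $m$ are comparable with $1$, by A1) and \eqref{eq:lip}. This completes the proof. \qed

\medskip
We record that, for all $t$,
\begin{equation}\label{eq:sizes}
|Y-Y^*|_t+|(Y^*)'|_t\le Cm,\qquad|K|_t+|\la Y^*,Y^*\ra-1|\le Cm^2.
\end{equation}

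\section{Asymptotic limit of the neck}\label{sec:limit}

We denote contraction with a vector $p$ by $\iota_p$, so that $\iota_p(x\wedge y)=\la p,x\ra y-\la p,y\ra x$. For the model \eqref{eq:flat}, $|\cdot|_t$ is the norm defined by $o(t)=\frac12(e^tn_++e^{-t}n_-)$. The vectors $n_+,n_-,e_1,e_2$ and the conformal Gauss map of the model are then mutually orthogonal for every $t$, and $|n_\pm|_t=\sqrt2e^{\mp t}$.

\begin{pro}\label{pro:limit}
Let $\min_j|t_k-t_k^j|\to\infty$. Apply M\"obius transformations so that $o(t_k)$ stays bounded in $\mathbb H^4$, and let $c_k$ be comparable with $m(t_k)$. Then $c_k\to0$, and the following holds along a subsequence.
\begin{itemize}
\item[1)] $F(t_k+t,\theta)$ converges to a map $F_\infty$ of the form \eqref{eq:flat}, and $Y(t_k+t,\theta)$ converges to a constant $Y_\infty$.
\item[2)] There is a vector $v\ne0$ orthogonal to $Y_\infty$ such that
\[
\frac{Y^*(t_k+t)-Y^*(t_k)}{c_k}\to tv,\qquad\frac\mu{c_k}\to Y_\infty\wedge v,\qquad\frac{m(t_k+t)}{c_k}\to|v|_t.
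\]
\item[3)] $\mu\wedge\mu/c_k^3$ converges to some $\omega\in\Lambda^4\R^{4,1}$. For either choice of sign,
\[
\la v,n_\pm\ra=0\quad\Longrightarrow\quad\iota_{n_\pm}\omega=\pm\la v,v\ra\,Y_\infty\wedge v\wedge n_\pm.
\]
\end{itemize}
\end{pro}

\begin{proof}
That $c_k\to0$, and Part 1), follow from A2), Theorem \ref{thm:decay} and \eqref{eq:frame}.

By Theorem \ref{thm:decay} and \eqref{eq:lip}, the functions $(\alpha,\beta)(t_k+t,\theta)/c_k$ are bounded in $L^2_{loc}$. The first two equations of \eqref{eq:system} are linear and elliptic in $(\alpha,\beta)$. Hence a subsequence converges in $C^\infty_{loc}$ to
\[
\hat\alpha=\sum_n\alpha_ne^{(n+1)t+in\theta},\qquad\hat\beta=\sum_n\beta_ne^{(n-1)t+in\theta},
\]
where $\alpha_n,\beta_n$ now denote constants. By \eqref{eq:Yw} and \eqref{eq:flat2}, $(Y(t_k+t,\theta)-Y^*(t_k))/c_k$ converges to a real map $y$ with
\[
y_w=\sum_na_ne^{nw},\qquad a_n=\alpha_nn_-+\beta_nn_++\alpha_{n-1}e+\beta_{n+1}\bar e.
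\]
Thus $y^*=tv$ with $v=2a_0$. Since $v$ is real, $\beta_1=\bar\alpha_{-1}$. Part 2) now follows from \eqref{eq:split} and \eqref{eq:sizes}.

For $n\ge1$, the coefficient of $e^{in\theta}$ in $y$ is $(e^{nt}a_n-e^{-nt}\bar a_{-n})/n$. Therefore
\[
\frac K{c_k^2}\to K_\infty=\big((y-y^*)\wedge y_t\big)^*=\sum_{n\ge1}\frac4n\re(a_n\wedge a_{-n}).
\]
By \eqref{eq:split}, $\mu\wedge\mu=2Y^*\wedge(Y^*)'\wedge K+K\wedge K$. So $\omega=2Y_\infty\wedge v\wedge K_\infty$.

Suppose that $\la v,n_+\ra=0$, that is, $\alpha_0=0$. Then $\la v,v\ra=16|\alpha_{-1}|^2$, and $|v|_t$ stays bounded as $t\to+\infty$. By Theorem \ref{thm:decay}, $\|(\hat\alpha,\hat\beta)(t)\|\le C|v|_t$, so all coefficients with positive rate vanish. This gives $a_n=0$ for $n\ge2$, and $a_1=\beta_1n_+$. Since $\la a_{-1},n_+\ra=-2\alpha_{-1}$, we find
\[
\iota_{n_+}K_\infty=8|\alpha_{-1}|^2n_+=\tfrac12\la v,v\ra n_+.
\]

Suppose instead that $\la v,n_-\ra=0$, that is, $\beta_0=0$. Then all coefficients with negative rate vanish. This gives $a_{-n}=0$ for $n\ge2$, and $a_{-1}=\alpha_{-1}n_-$. Since $\la a_1,n_-\ra=-2\beta_1$, we find
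\[
\iota_{n_-}K_\infty=-8|\alpha_{-1}|^2n_-=-\tfrac12\la v,v\ra n_-.
\]
In each case the vector $n_\pm$ is orthogonal to $Y_\infty$ and $v$, and Part 3) follows.
\end{proof}

\section{The position of the necks}\label{sec:position}

This section proves Theorem \ref{thm:position}. By A2) and Theorem \ref{thm:decay}, $m$ tends to zero at the midpoints of the necks. So $m_0\to0$, and $\min_j|t_k^j|\to\infty$. We apply M\"obius transformations so that $o(0)$ is a fixed point $o_0\in\mathbb H^4$, and we put
\[
\phi(t)=-\la F^*(t),o_0\ra.
\]
This function is $T_k$-periodic and comparable with $e^{\dist(o(t),o_0)}$. A boost of length $\rho$ has norm $e^\rho$ both on vectors and on bivectors. Hence
\begin{equation}\label{eq:compare}
|x|_t\le C\phi(t)|x|_0,\qquad|x|_0\le C\phi(t)|x|_t\qquad(x\in\R^{4,1}\text{ or }x\in\Lambda^2\R^{4,1}).
\end{equation}

\subsection{Visible necks}
By \eqref{eq:frame}, $F_{tt}-F_{\theta\theta}=-2\re(s)F+4\re(\kappa)Y$. Taking the mean,
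\begin{equation}\label{eq:Fmean}
(F^*)''=\big(-2\re(s)F+4\re(\kappa)Y\big)^*.
\end{equation}
On a neck this gives $|\phi''-\phi|\le C\eta\phi$, with $C$ independent of $\eta$ and $R$. We may assume that $\eta$ was chosen so small that $\phi''\ge\phi/4$ there. If $\tau^j$ is the minimum point of $\phi$ on $J_j$, then
\begin{equation}\label{eq:cosh}
\phi(t)\ge\phi(\tau^j)\cosh\frac{t-\tau^j}2\qquad(t\in J_j).
\end{equation}
On the intervals $|t-t^j|\le R$, \eqref{eq:compare} gives $\phi\ge C^{-1}m/m_0\to\infty$.

After passing to a subsequence, each $\phi(\tau^j)$ either stays bounded or tends to infinity. In the first case we call $J_j$ \emph{visible}. The neck containing $0$ is visible.

If $J_j$ is visible, then $o(\tau^j)$ is bounded and $m(\tau^j)$ is comparable with $m_0$. So Proposition \ref{pro:limit} applies at $\tau^j$ with $c_k=m_0$, and no further M\"obius transformation is needed. In particular, the limits
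\[
\hat\mu=\lim\mu/m_0,\qquad\omega=\lim\mu\wedge\mu/m_0^3
\]
are the same for all visible necks.

\subsection{Proof of Theorem \ref{thm:position}}
Suppose that the first assertion fails. Then along a subsequence there are $t_k$ with
\begin{equation}\label{eq:contra}
\frac{m(t_k)}{m_0\,\phi(t_k)}\to0.
\end{equation}
Since $m\ge m_0$, we have $\phi(t_k)\to\infty$. Let $\tau^-\le t_k\le\tau^+$ be the points $\tau^j$ of visible necks that are nearest to $t_k$ on either side. As $\log\phi$ is uniformly Lipschitz, $|t_k-\tau^\pm|\to\infty$. We write $(Y^\pm,v^\pm,n_+^\pm,n_-^\pm)$ for the limit data of Proposition \ref{pro:limit} at $\tau^\pm$.

\medskip
{\bf Step 1.} {\it The neck at $\tau^-$ ends where the neck at $\tau^+$ begins.}

Put $P=F^*/\phi$. The vector $\phi^2P'$ is, up to sign, the contraction of $F^*\wedge(F^*)'$ with $o_0$. Since $|F^*\wedge(F^*)'|_t\le C$, \eqref{eq:compare} gives $|P'|_0\le C/\phi$.

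Between $\tau^-$ and $\tau^+$ there are only parts of two visible necks, at most $N$ invisible necks, and at most $N$ intervals $|t-t^j|\le R$. By \eqref{eq:cosh}, for fixed $L$,
\[
\int_{\tau^-+L}^{\tau^+-L}|P'|_0\,dt\le Ce^{-L/2}+o(1).
\]
We let $k\to\infty$ and then $L\to\infty$, and use \eqref{eq:flat}. It follows that $P(t_k)$ converges to a null vector $p$ which is a multiple of both $n_+^-$ and $n_-^+$.

\medskip
{\bf Step 2.} {\it We have $\la v^\pm,p\ra=0$.}

The vector $x_k=\iota_{F^*(t_k)}\mu$ satisfies $|\la x_k,x_k\ra|\le|x_k|_{t_k}^2\le Cm(t_k)^2$. Dividing by $m_0^2\phi(t_k)^2$ and using \eqref{eq:contra}, we get $\la\iota_p\hat\mu,\iota_p\hat\mu\ra=0$. On the other hand, $\hat\mu=Y^\pm\wedge v^\pm$ and $\la p,Y^\pm\ra=0$. So $\iota_p\hat\mu=-\la v^\pm,p\ra Y^\pm$, and the claim follows.

\medskip
{\bf Step 3.} {\it The contradiction.}

We have $\la v^\pm,v^\pm\ra=\la\hat\mu,\hat\mu\ra$. By Steps 1 and 2, Part 3) of Proposition \ref{pro:limit} applies to both necks, with opposite signs:
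\[
\la\hat\mu,\hat\mu\ra\,\hat\mu\wedge p=\iota_p\omega=-\la\hat\mu,\hat\mu\ra\,\hat\mu\wedge p.
\]
Hence $\la v^-,v^-\ra=0$ or $Y^-\wedge v^-\wedge p=0$. Since $v^-$ is orthogonal to $Y^-$ and to the null vector $p$, in both cases $v^-$ is a multiple of $p$, and therefore of $n_+^-$. By Part 2) of Proposition \ref{pro:limit}, $m(\tau^-+L)/m_0$ converges to a constant times $e^{-L}$. For large $L$ this contradicts the minimality of $m_0$.

\medskip
This proves the first assertion. Since $m\le C$, it implies $\phi\le C/m_0$. By \eqref{eq:cosh}, each neck has length at most $C\log(1/m_0)$, and the bound on $T_k$ follows. \qed

\section{Proof of Theorem \ref{thm:chain}}\label{sec:chain}

Suppose that $f_k$ satisfies A1) and A2). We pass to the subsequence given by Theorem \ref{thm:position} and keep the notation of Section \ref{sec:position}.

\subsection{A pencil of spheres}
Let
\[
\mu_0=Y^*(0)\wedge(Y^*)'(0)=Y_0\wedge v_0,
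\]
where $Y_0$ is the unit vector in the direction of $Y^*(0)$ and $\la Y_0,v_0\ra=0$. Put $\Pi=\operatorname{span}\{Y_0,v_0\}$ and $q=\la v_0,v_0\ra$. By \eqref{eq:sizes}, $|q|\le Cm_0^2$, so Theorem \ref{thm:position} gives
\begin{equation}\label{eq:short}
|q|\,T_k^2\to0.
\end{equation}
By \eqref{eq:split}, \eqref{eq:sizes}, \eqref{eq:compare} and Theorem \ref{thm:position}, we have for \emph{every} $t$
\begin{equation}\label{eq:mu0}
|\mu-\mu_0|_t\le C\phi(t)\,m_0^2\le Cm_0\,m(t)\le Cm(t)^2.
\end{equation}
In particular, $|\mu_0|_t$ is comparable with $m(t)$.

By \eqref{eq:split} and \eqref{eq:mu0}, $|Y^*\wedge\mu_0|_t\le Cm^2$. The distance from $Y^*(t)$ to $\Pi$ in the norm $|\cdot|_t$ equals $|Y^*\wedge\mu_0|_t/|\mu_0|_t$, so it is at most $Cm$. Therefore, whenever $m(t)$ is below a fixed small constant, we can choose
\begin{equation}\label{eq:hatY}
\hat Y(t)\in\Pi\quad\text{with}\quad\la\hat Y,\hat Y\ra=1,\qquad|\hat Y(t)-Y^*(t)|_t\le C_0\,m(t).
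\end{equation}
We take $\hat Y(0)=\hat Y(T_k)=Y_0$. No continuity of $\hat Y$ is needed. Define $\Delta(t,t')\in\R$ by
\[
\hat Y(t)\wedge\hat Y(t')=\Delta(t,t')\,\mu_0.
\]
By \eqref{eq:lip}, \eqref{eq:sizes} and \eqref{eq:hatY}, $|\hat Y(t)-\hat Y(t')|_t\le C(L)m(t)$ if $|t-t'|\le L$. Hence
\begin{equation}\label{eq:bounded}
|\Delta(t,t')|\le C(L)\qquad\text{if }|t-t'|\le L.
\end{equation}
This holds also when a catenoid lies between $t$ and $t'$.

\subsection{The spheres advance}

\begin{lem}\label{lem:advance}
There are $L_0,R_0>0$ such that, for large $k$ and every $t$ with $\min_j|t-t^j|\ge R_0$, the vectors $\hat Y(t)$ and $\hat Y(t+L_0)$ are defined, and
\[
\Delta(t,t+L_0)\ge1,\qquad\la\hat Y(t),\hat Y(t+L_0)\ra>0.
\]
\end{lem}

\begin{proof}
We shall choose $L_0$ depending only on $C_0$. If no $R_0$ works, the conclusion fails along a subsequence at points $t_k$ with $\min_j|t_k-t_k^j|\to\infty$. We apply Proposition \ref{pro:limit} at $t_k$. The M\"obius normalization in that proposition does not affect $\Delta$. Since $m(t_k+\tau)\to0$ for fixed $\tau$, the vectors in question are defined and their inner product tends to $1$.

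By \eqref{eq:mu0}, $\mu_0/c_k\to Y_\infty\wedge v$. For any finite set of values of $\tau$ we may assume that
\[
\hat Y(t_k+\tau)=Y^*(t_k)+c_k\big(\tau v+\xi(\tau)+o(1)\big),\qquad|\xi(\tau)|_\tau\le C_0|v|_\tau.
\]
Then $\Delta(t_k+\tau,t_k+\tau')$ converges to a number $\Delta_\infty(\tau,\tau')$ which satisfies
\begin{equation}\label{eq:Dinf}
\big(\Delta_\infty(\tau,\tau')-(\tau'-\tau)\big)\,v=\xi(\tau')-\xi(\tau)\mod Y_\infty.
\end{equation}
In particular, $\Delta_\infty$ is additive.

Decompose $v$ along $\R n_+$, $\operatorname{span}\{e_1,e_2\}$ and $\R n_-$. The $|\cdot|_\tau$-norms of the three components are constant multiples of $e^{-\tau}$, $1$ and $e^\tau$. So $[0,L_0]$ splits into at most three intervals, on each of which one component is the largest.

Let $[\tau,\tau']$ be such an interval, and project \eqref{eq:Dinf} onto the corresponding summand. On that summand, the norms $|\cdot|_\tau$ and $|\cdot|_{\tau'}$ are proportional. The projections of $\xi(\tau)$ and $\xi(\tau')$ are therefore at most $\sqrt3C_0$ times as long as the projection of $v$. Hence
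\[
|\Delta_\infty(\tau,\tau')-(\tau'-\tau)|\le2\sqrt3\,C_0.
\]
Adding, we get $\Delta_\infty(0,L_0)\ge L_0-6\sqrt3C_0$. For $L_0=6\sqrt3C_0+2$ this is a contradiction.
\end{proof}

\subsection{End of the proof}
Let $\cs$ and $\sn$ solve $y''=-qy$ with initial data $(1,0)$ and $(0,1)$. The unit spacelike vectors of $\Pi$ are $\pm Y^\lambda$, where
\[
Y^\lambda=\cs(\lambda)\,Y_0+\sn(\lambda)\,v_0,\qquad\lambda\in\R.
\]
They satisfy
\[
Y^\lambda\wedge Y^{\lambda'}=\sn(\lambda'-\lambda)\,\mu_0,\qquad\la Y^\lambda,Y^{\lambda'}\ra=\cs(\lambda'-\lambda).
\]

Choose points $0=r_0<r_1<\dots<r_M=T_k$, all at distance at least $R_0$ from the $t^j$. We can arrange that all steps $r_{i+1}-r_i$ are uniformly bounded, and that all but at most $N+1$ of them equal $L_0$. Then $M$ is comparable with $T_k$, so $M\to\infty$.

By \eqref{eq:bounded} and $q\to0$, we can choose inductively $\lambda_0=0,\lambda_1,\dots,\lambda_M$ such that
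\[
\hat Y(r_i)=\pm Y^{\lambda_i},\qquad|\lambda_{i+1}-\lambda_i|\le C.
\]
Then $\cs(\lambda_{i+1}-\lambda_i)>0$. On a step of length $L_0$, Lemma \ref{lem:advance} shows first that the signs at $r_i$ and $r_{i+1}$ agree, and then that $\sn(\lambda_{i+1}-\lambda_i)\ge1$. So $\lambda_{i+1}-\lambda_i\ge\frac12$ on these steps. Consequently
\[
0<\tfrac12(M-N-1)-C(N+1)\le\lambda_M\le CT_k.
\]
By \eqref{eq:short}, $\sn(\lambda_M)=(1+o(1))\lambda_M\ne0$. But $\hat Y(T_k)=Y_0$ forces $\sn(\lambda_M)=0$. This contradiction proves Theorem \ref{thm:chain}. \qed

\section{Proof of Theorems \ref{thm:main} and \ref{thm:alt}}\label{sec:proof}

Let $f_k$ be Willmore tori with bounded energy. We parametrize them conformally by $\C/\Gamma_k$, where
\[
\Gamma_k=2\pi i\,\Z+(T_k+i\vartheta_k)\,\Z,\qquad T_k\ge\sqrt3\,\pi,\quad|\vartheta_k|\le\pi.
\]

\begin{defi}
A \emph{blow-up limit} is an immersion $f:D\to S^3$ with bounded invariants $(\kappa,s)$ which is a $C^\infty_{loc}$ limit of M\"obius images of $f_k(w_k+\rho_kw)$ along a subsequence. Here either $D=\C$ and $\rho_k\to0$, or $D=\R\times S^1$, $\rho_k=1$ and $T_k\to\infty$.
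\end{defi}

In both cases compact subsets of $D$ embed into the torus for large $k$. So $\int_D|\kappa|^2<\infty$, and every M\"obius image of $f$ has area at most $\sup_kW(f_k)$. We regard $D$ as $S^2$ with one or two punctures.

\subsection{Classification of the blow-up limits}
We use the following results.
\begin{itemize}
\item[F1)] A connected Willmore surface in $S^3$ whose quartic differential \eqref{eq:Q} vanishes is either totally umbilic, or becomes minimal under stereographic projection from some point $x_0\in S^3$ \cite{Br}.
\item[F2)] A conformal immersion of a punctured disc into $\R^n$ with finite area and $\int|A|^2<\infty$ extends to a $W^{2,2}$ map of the disc. In particular it extends continuously \cite[Theorem 3.1]{KL}.
\item[F3)] Each end of a complete minimal surface of finite total curvature in $\R^3$ has a blow-down which is a plane with some multiplicity $\nu_i\ge1$. If the surface is immersed and has genus zero, its total curvature is $2\pi(2-\sum(\nu_i+1))$ and is a multiple of $4\pi$. If moreover it has two ends and total curvature $-4\pi$, it is a catenoid \cite{JM,O}.
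\item[F4)] The plane and the catenoid are the only complete embedded minimal surfaces in $\R^3$ of genus zero and finite total curvature \cite{LoR}.
\end{itemize}

\begin{lem}\label{lem:class}
Let $f$ be a blow-up limit.
\begin{itemize}
\item[1)] If $f$ is totally umbilic, then either $D=\C$ and $s=0$, or $D=\R\times S^1$ and $s=-\ell^2/2$ for an integer $\ell\ge1$.
\item[2)] Otherwise, a stereographic projection $X$ of $f$ extends to a non-planar complete branched minimal surface of genus zero and finite total curvature. The total multiplicity $\nu$ of its ends satisfies $4\pi\nu\le\sup_kW(f_k)$.
\item[3)] If $X$ is a simply covered catenoid, then $D=\R\times S^1$, and $(\kappa,s)$ is a translate of the second pair in \eqref{eq:models}.
\end{itemize}
\end{lem}

\begin{proof}
1) In this case $f$ is a conformal local diffeomorphism into a round sphere, and it has finite area. So it is a rational map whose critical points lie at the punctures. Up to a M\"obius transformation it is $w$ or $e^{\ell w}$.

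2) The function $Q$ of \eqref{eq:Q} is holomorphic, so it is constant on each torus, and hence constant for $f$. The function $\kappa$ lies in $L^2(D)$ and has bounded derivatives of all orders. So it tends to zero at the punctures together with its derivatives, and $Q=0$. Let $X$ be the minimal surface given by F1).

By F2), $f$ extends continuously to $S^2$. Each point of $D\cap f^{-1}(x_0)$ contributes $4\pi$ to the limit, as $\delta\to0$, of the spherical area of $\delta X$. So $f^{-1}(x_0)$ is finite. At a puncture which is not mapped to $x_0$, the harmonic map $X$ is bounded and extends smoothly, possibly with a branch point. Thus $X$ is a proper branched minimal immersion of $S^2\setminus f^{-1}(x_0)$. Its total curvature is $-4\int|\kappa|^2$. By F3), the spherical area of $\delta X$ tends to $4\pi\nu$, which gives the bound on $\nu$.

3) The support function of the minimal surface $X$ is a component of $Y$. It is unbounded on each end of a catenoid, whereas $Y$ is smooth on $D$. So both ends lie at punctures. Hence $D=\R\times S^1$, and the parametrization is the standard one up to $w\mapsto\pm w+c$.
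\end{proof}

The use of F4) in the next lemma follows Li \cite{Li}.

\begin{lem}\label{lem:cat}
Under assumption a) or b) of Theorem \ref{thm:main}, the surface $X$ of Lemma \ref{lem:class} is a simply covered catenoid.
\end{lem}

\begin{proof}
Assume b), so that $\nu\le2$. By the monotonicity formula, a point of density at least $\nu$ would force $X$ to be planar. So $\nu=2$ and $X$ has no branch points. A single end of multiplicity two would give total curvature $-2\pi$, which F3) excludes. Hence $X$ has two ends and total curvature $-4\pi$, and it is a catenoid.

Assume a). Let $E\subset\R^3$ be the finite set of images of the punctures, and consider $X$ over $\R^3\setminus E$. Two local sheets of a minimal surface through the same point either coincide near it or cross transversally at some nearby point. A transversal crossing would persist for the embeddings $f_k$. So the sheets coincide, and $X$ is a finite connected covering of a properly embedded surface $\Sigma\subset\R^3\setminus E$. Since $\R^3\setminus E$ is simply connected, $\Sigma$ is two-sided.

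Along any loop in $\Sigma$, the approximating embeddings order the sheets of this covering by height. The monodromy preserves the order, so it is trivial. Thus $X$ is injective outside a finite set.

Near a branch point, $X$ would be a multi-valued graph, which meets itself over every small circle. Two unbranched sheets through one point meet along curves. Both are now excluded, so $X$ is an embedding. By F4) it is a catenoid.
\end{proof}

\subsection{Proof of Theorem \ref{thm:alt}}
By Lemma \ref{lem:class}, we may assume that every blow-up limit is totally umbilic or a simply covered catenoid. We must find a convergent subsequence.

\medskip
{\bf Step 1.} {\it The functions $|\kappa_k|+|s_k|^{1/2}$ are uniformly bounded.}

Otherwise, let $\rho_k^{-1}\to\infty$ be their maxima along a subsequence, attained at $w_k$. The invariants of $f_k(w_k+\rho_kw)$ are $(\rho_k\kappa_k,\rho_k^2s_k)$. By Lemma \ref{lem:elliptic} we obtain a blow-up limit on $\C$ with $|\kappa(0)|+|s(0)|^{1/2}=1$. This is impossible by Parts 1) and 3) of Lemma \ref{lem:class}.

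\medskip
{\bf Step 2.} {\it The sequence $T_k$ is bounded.}

Suppose that $T_k\to\infty$ along a subsequence. By Step 1 and Lemma \ref{lem:elliptic}, every sequence of translates in $t$ has a subsequence with a blow-up limit on $\R\times S^1$.

Consider families $t_k^1,\dots,t_k^N$, defined along a further subsequence, whose mutual distances modulo $T_k$ tend to infinity and at which the limits are catenoids centered at $t=0$. Each catenoid carries the energy $4\int|\kappa|^2=4\pi$. So $N$ is bounded, and we choose a family with $N\ge0$ maximal.

By maximality, all limits taken far from this family are totally umbilic. Thus, away from the catenoids, $(\kappa_k,s_k)$ is uniformly close to the discrete set $\{(0,-\ell^2/2):\ell\ge1\}$. By continuity, $\ell$ is constant on each component of this region.

If $N\ge1$, then $\ell=1$ everywhere, because the Schwarzian of the catenoid tends to $-\frac12$ at both ends. So A1) and A2) hold, which contradicts Theorem \ref{thm:chain}.

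If $N=0$, then a subsequence of $(\kappa_k,s_k)$ converges uniformly to $(0,-\ell^2/2)$. By \eqref{eq:Fmean}, the positive function $\phi=-\la F^*,o(0)\ra$ satisfies $\phi''=(\ell^2+o(1))\phi$. This is impossible, since $\phi$ is periodic.

\medskip
By Step 2, a subsequence of the lattices $\Gamma_k$ converges to a lattice $\Gamma$. By Step 1 and Lemma \ref{lem:elliptic}, M\"obius images of $f_k$ subconverge in $C^\infty_{loc}(\C)$ to a $\Gamma$-periodic Willmore immersion. We compose with linear maps which take $\Gamma$ to $\Gamma_k$ and converge to the identity. This gives smooth convergence on the torus. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Lemma \ref{lem:cat} excludes the second alternative of Theorem \ref{thm:alt}. \qed

\section{Two examples}\label{sec:ex}

The examples below are not used in the proofs.

\subsection{The rotating plane}
In \cite{LYZ} the Willmore cylinders
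\[
\big(e^{-t}\cos(lt)\cos\theta,\ e^{-t}\sin\theta,\ e^{-t}\sin(lt)\cos\theta\big)
\]
serve as the model of a neck with nonzero residue. They are invariant under a one-parameter group of similarities, so $m$ is constant along them. As $l\to0$ they correspond to a spacelike vector $v$ orthogonal to both $n_+$ and $n_-$. Part 3) of Proposition \ref{pro:limit} shows that such a neck has a preferred direction, which is recorded in $\mu\wedge\mu$. This is what prevents an incoming and an outgoing neck of this type from meeting in Section \ref{sec:position}.

\subsection{Tori of revolution}
If $\kappa$ is a real function of $t$, then \eqref{eq:GW} reduces to
\[
s=4\kappa^2+s_0,\qquad\kappa''+8\kappa^3+2s_0\kappa=0,
\]
with $s_0$ constant. The catenoid is the homoclinic solution for $s_0=-\frac12$. The positive periodic solutions are Jacobi $\operatorname{dn}$ functions, and they describe free elastic curves in the hyperbolic plane. Langer and Singer \cite{LS} showed that there are closed curves of this kind with elliptic modulus arbitrarily close to $1$. The corresponding Willmore tori look locally like the chains in A1) and A2), but their number of catenoids tends to infinity. So the bound on $N$ cannot be removed from Theorem \ref{thm:chain}.

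\appendix
\section{The structure equations}

We recall the formalism of \cite{BPP} in codimension one. Let $G$ be the null vector orthogonal to $F_t,F_\theta,Y$ with $\la F,G\ra=-1$. The frame $(F,F_w,F_\bw,G,Y)$ satisfies
\begin{equation}\label{eq:frame}
\begin{aligned}
F_{ww}&=-\tfrac s2F+\kappa Y,&\qquad F_{w\bw}&=-|\kappa|^2F+\tfrac12G,\\
G_w&=-2|\kappa|^2F_w-sF_\bw+2\kappa_\bw Y,&\qquad Y_w&=2\kappa_\bw F-2\kappa F_\bw,
\end{aligned}
\end{equation}
together with the conjugate equations. For a Willmore immersion, the Gauss, Codazzi and Willmore equations are
\begin{equation}\label{eq:GW}
s_\bw=6\,\overline{\kappa_\bw}\,\kappa+2\bar\kappa\kappa_w,\qquad\kappa_{\bw\bw}+\tfrac12\bar s\kappa=0.
\end{equation}
They imply $\Delta Y+8|\kappa|^2Y=0$. Hence $\mu=(Y\wedge Y_t)^*$ is independent of $t$, and the coefficient
\begin{equation}\label{eq:Q}
Q=\la Y_{ww},Y_{ww}\ra=4\big(\kappa\kappa_{w\bw}+\kappa^2|\kappa|^2-\kappa_w\kappa_\bw\big)
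\end{equation}
of Bryant's quartic differential is holomorphic. We have $|\mathring A|^2dV=8|\kappa|^2dt\,d\theta$. For a torus, the Gauss--Bonnet theorem then gives $W=4\int|\kappa|^2dt\,d\theta$.

\begin{lem}\label{lem:elliptic}
Consider a sequence of conformal Willmore immersions of $\C$ or $\R\times S^1$ whose invariants $(\kappa,s)$ are uniformly bounded. Then all derivatives of the invariants are uniformly bounded. After M\"obius transformations, a subsequence converges in $C^\infty_{loc}$ to a conformal Willmore immersion.
\end{lem}

\begin{proof}
The operators $\partial_\bw^2$ and $\partial_\bw$ are elliptic. The second equation of \eqref{eq:GW} bounds $\kappa$ in $W^{2,p}_{loc}$, and the first then bounds $s$ in $W^{1,p}_{loc}$, for all $p<\infty$. Iterating gives bounds on all derivatives. We normalize the frame at one point by a M\"obius transformation. The linear system \eqref{eq:frame} then bounds the frame in $C^\infty_{loc}$.
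\end{proof}

On a cylinder, under the same bounds, \eqref{eq:frame} shows that the frames at any two points of $[t-1,t+1]\times S^1$ differ by a bounded matrix. The number $-\la F^*,F^*\ra$ is the average of $-\la F(t,\theta),F(t,\theta')\ra$ over $(\theta,\theta')$. This function is nonnegative and bounded, and it equals $\frac12(\theta-\theta')^2+O(|\theta-\theta'|^3)$. So $-\la F^*,F^*\ra$ is bounded above and below by positive constants. Therefore $o(t)$ is well defined, it is uniformly Lipschitz in $t$, and $|\cdot|_t$ is uniformly equivalent to the norm defined by the frame.

\begin{thebibliography}{99}
\bibitem{Ber} Y. Bernard, Noether's theorem and the Willmore functional, \emph{Adv. Calc. Var.} 9 (2016).
\bibitem{BR} Y. Bernard and T. Rivi\`ere, Energy quantization for Willmore surfaces and applications, \emph{Ann. of Math.} 180 (2014).
\bibitem{Br} R. Bryant, A duality theorem for Willmore surfaces, \emph{J. Differential Geom.} 20 (1984).
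\bibitem{BPP} F. Burstall, F. Pedit and U. Pinkall, Schwarzian derivatives and flows of surfaces, \emph{Contemp. Math.} 308 (2002).
\bibitem{CS} H. I. Choi and R. Schoen, The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature, \emph{Invent. Math.} 81 (1985).
\bibitem{JM} L. Jorge and W. Meeks, The topology of complete minimal surfaces of finite total Gaussian curvature, \emph{Topology} 22 (1983).
\bibitem{KL} E. Kuwert and Y. Li, $W^{2,2}$-conformal immersions of a closed Riemann surface into $\R^n$, \emph{Comm. Anal. Geom.} 20 (2012).
\bibitem{KS} E. Kuwert and R. Sch\"atzle, Removability of point singularities of Willmore surfaces, \emph{Ann. of Math.} 160 (2004).
\bibitem{LSch} T. Lamm and R. Sch\"atzle, Conformal Willmore tori in $\R^4$, \emph{J. Reine Angew. Math.} 742 (2018).
\bibitem{LS} J. Langer and D. Singer, The total squared curvature of closed curves, \emph{J. Differential Geom.} 20 (1984).
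\bibitem{LR} P. Laurain and T. Rivi\`ere, Energy quantization of Willmore surfaces at the boundary of the moduli space, \emph{Duke Math. J.} 167 (2018).
\bibitem{Li} Y. Li, Some remarks on Willmore surfaces embedded in $\R^3$, \emph{J. Geom. Anal.} 26 (2016).
\bibitem{LY} Y. Li and H. Yin, 3-circle theorem for Willmore surface I, arXiv:2406.02828.
\bibitem{LYZ} Y. Li, H. Yin and J. Zhou, 3-circle theorem for Willmore surfaces II: degeneration of the complex structure, arXiv:2411.06453.
\bibitem{LoR} F. L\'opez and A. Ros, On embedded complete minimal surfaces of genus zero, \emph{J. Differential Geom.} 33 (1991).
\bibitem{Mq} N. Marque, Minimal bubbling for Willmore surfaces, arXiv:1906.00248.
\bibitem{Mt} D. Martino, Energy quantization for Willmore surfaces with bounded index, arXiv:2305.08668.
\bibitem{O} R. Osserman, \emph{A Survey of Minimal Surfaces}, Dover, 1986.
\bibitem{P} U. Pinkall, Hopf tori in $S^3$, \emph{Invent. Math.} 81 (1985).
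\bibitem{R} T. Rivi\`ere, Analysis aspects of Willmore surfaces, \emph{Invent. Math.} 174 (2008).
\bibitem{SSW} C. Scharrer, M. Schlierf and A. West, Bubble classification of immersions at the boundary of the moduli space with $8\pi$ Willmore energy, arXiv:2604.05932.
\end{thebibliography}

\end{document}
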